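# The three-dimensional cubic NLS with $\Phi^4_3$ data: invariant global solutions and uniqueness to all orders in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalized defocusing cubic nonlinear Schrödinger equation on $\mathbb T^3$ with data drawn from its Gibbs measure, the complex $\Phi^4_3$ measure. This problem is probabilistically critical. We prove that the Galerkin approximations are tight, and that every limit is a global solution whose law at each time is $\Phi^4_3$. We also prove that the whole sequence of approximations is Cauchy on $[-\tau,\tau]$ up to an error $O(\tau^A)$, for every $A$. In particular, two such solutions with the same data agree to infinite order at $t=0$. Exact uniqueness is not proved.

## 1. Introduction

### 1.1. Earlier work

Bourgain proved invariance of the Gibbs measure for NLS on $\mathbb T$ [6] and for the defocusing cubic equation on $\mathbb T^2$ [7]. Deng, Nahmod and Yue treated all odd powers on $\mathbb T^2$ [13].

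On $\mathbb T^3$, the known results concern the smoothed nonlinearity $(V*|u|^2)u$ with $|\widehat V(k)|\lesssim\langle k\rangle^{-\beta}$. Bourgain [8] constructed strong solutions for $\beta>2$, and Deng, Nahmod and Yue [11] reached $\beta$ slightly below $1$. The paper [11] singles out the cubic equation, $\beta=0$, as an outstanding open problem. It is critical for the probabilistic scaling, so it lies outside the random tensor theory [12]. The corresponding wave problem, which is subcritical, was solved in [9].

The compactness method [1, 2, 10, 19] gives invariant solutions without uniqueness when the nonlinearity is integrable on the Gibbs ensemble. The uniform bound it uses fails here; see (1.4). To my knowledge, not even weak solutions of the cubic NLS with $\Phi^4_3$ data were previously known.

### 1.2. Results

Give $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ its normalized measure. Write $u=\sum u_ke^{ik\cdot x}$, $\omega_k=\langle k\rangle^2=1+|k|^2$ and $c_k=1/\omega_k$. The letters $N,M,K,L$ denote elements of $\{1,2,4,\dots\}$. Let $\Pi_N$ be the projection to $\langle k\rangle\le N$, with range $V_N$. Under the measure $\gamma_N$ on $V_N$, the $u_k$ are independent centered complex Gaussians with $\mathbb E|u_k|^2=c_k$. Set
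$$a_N=\sum_{\langle k\rangle\le N}c_k,\qquad J_N(k)=\sum_{\substack{k_1-k_2+k_3=k\\ \langle k_j\rangle\le N}}c_{k_1}c_{k_2}c_{k_3},\qquad b_N=2J_N(0)\asymp\log 2N .$$
With $v=\Pi_Nu$, define
$$m_N(u)=\int(|v|^2-a_N),\qquad U_N(u)=\frac12\int(|v|^4-4a_N|v|^2+2a_N^2),$$
$$\mathcal N_N(u)=\Pi_N(|v|^2v)+(b_N-2a_N)v .$$
Up to a deterministic phase, the Galerkin truncation of the cubic NLS is
$$i\partial_tu=(1-\Delta)u+\mathcal N_N(u),\qquad u\in V_N. \tag{1.1}$$
Its flow $\Phi^N_t$ is global and Hamiltonian. It preserves $m_N$ and the probability measure
$$\mu_N\propto e^{-U_N-b_Nm_N}\gamma_N .$$

Fix $s>1/2$. The measures $\mu_N$ converge on $H^{-s}$ to the complex $\Phi^4_3$ measure $\mu$. (See [3, 18] for other constructions of the real and complex models.) Proposition 3.3 proves this convergence, together with
$$\|(\Pi_N)_*\mu-\mu_N\|_{\rm TV}\lesssim N^{-1/3} \tag{1.2}$$
and the $\mu$-almost sure existence of the renormalized mass $m=\lim m_N$. The limiting equation is
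$$i\partial_tu=(1-\Delta)u+\lim_{M\to\infty}\mathcal N_M(u). \tag{1.3}$$
We take this limit in space-time distributions. At a fixed time, integration by parts gives
$$\int|\partial_tu_k|^2\,d\mu_N=\omega_k+b_N+2\int m_N\,d\mu_N\longrightarrow\infty . \tag{1.4}$$

For a path $u$, put
$$\rho^M_k(t)=u_k(t)-u_k(0)+i\int_0^t\big(\omega_ku_k+\mathcal N_M(u)_k\big)\,dt' .$$

**Definition.** A *Gibbs solution* is a random element $u$ of $C(\mathbb R;H^{-s})$ with the following properties. For each $t$, $u(t)$ has law $\mu$ and $m(u(t))=m(u(0))$ almost surely. Moreover, for all finite $p,T$ and all $k,M$,
$$\big\|\,\|\rho^M_k\|_{C^{3/5}[-T,T]}\big\|_{L^p}\le C_{p,T}\langle k\rangle^4M^{-1/30}. \tag{1.5}$$

By Borel–Cantelli, almost every path of a Gibbs solution satisfies (1.3) in $\mathcal D'(\mathbb R\times\mathbb T^3)$.

**Theorem 1 (existence and invariance).** *Let $\phi$ have law $\mu$, and let $u^N(t)=\Phi^N_t(\Pi_N\phi)$. The laws of $u^N$ are tight on $C(\mathbb R;H^{-s})$, and every limit point is the law of a stationary Gibbs solution. In particular, (1.3) has a global solution for $\mu$-almost every initial datum.*

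**Theorem 2 (uniqueness to all orders).** *For every $A\ge1$ there is $B$ such that, for $0<\tau\le1/2$ and all $N,N'\ge\tau^{-B}$,*
$$\mathbb P\Big(\sup_{|t|\le\tau}\|u^N(t)-u^{N'}(t)\|_{H^{-s}}>\tau^A\Big)\le C_A\tau^A .$$
*The same holds with $u^{N'}$ replaced by any Gibbs solution $u$ with $u(0)=\phi$; the constant then also depends on those in (1.5). Consequently, two Gibbs solutions with the same initial value almost surely satisfy*
$$\|u(t)-u'(t)\|_{H^{-s}}=O(|t|^A)\quad\text{as }t\to0,\text{ for every }A.$$

These solutions are not free evolutions in disguise (Remark 4.3). The counterterm $b_N$ is necessary. Omitting it multiplies $u^N$ by $e^{itb_N}$, and tightness then forces convergence to zero as a space-time distribution.

**What is not proved.** I do not show that the error in Theorem 2 vanishes on a fixed time interval. Convergence of the whole sequence to a deterministic flow, which is the strong form of the problem in [11], remains open.

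### 1.3. Method

Invariance reduces both theorems to estimates of explicit polynomials at a single time.

For Theorem 1, each dyadic increment of the nonlinearity is a time derivative up to a power saving. The normal form that shows this reproduces the counterterm $b_N$, and a bootstrap with Young integrals makes the estimate uniform in $N$.

For Theorem 2, we bound the remainder of a finite Duhamel expansion by stationarity, an idea of Lukkarinen and Spohn [17]. The main new estimate, Proposition 5.1, gains a power of $\tau$ proportional to the order and loses only an arbitrarily small power of the cutoff.

The drift in Section 3 is adapted from Barashkov and Gubinelli [3], and the power counting in Section 2 is classical. Defining the nonlinearity only after time integration is analogous to the energy solutions of [16].

## 2. Diagrams and power counting

Constants may depend on $s,p,\varepsilon$ and on the size of the diagrams, but never on cutoffs or frequencies. We write $X\lessapprox Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for all $\varepsilon>0$. Objects with index $1/2$ are zero. We put $u_k^+=u_k$ and $u_k^-=\bar u_k$. Colons denote Wick ordering with respect to $\gamma_N$, so that
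$$U_N=\frac12\sum_{\substack{k_1-k_2+k_3-k_4=0\\ \langle k_j\rangle\le N}}{:}u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}{:}\,.$$

Since $(c*c)(l)\lesssim\langle l\rangle^{-1}$, we have $J_N(k)\lesssim\log 2N$. The increment $\delta J_N=J_N-J_{N/2}$ satisfies $\delta J_N(0)\asymp1$ and
$$|\delta J_N(k)-\delta J_N(0)|\lesssim |k|/N. \tag{2.1}$$
Indeed, $\delta J_N=f*g$, where $f_l=c_l\mathbf 1_{N/2<\langle l\rangle\le N}$ and $0\le g_l\lesssim\langle l\rangle^{-1}\mathbf 1_{|l|\le2N}$. This gives $\delta J_N\lesssim1$. For $1\le|k|\le N/10$, the function $f(k-\cdot)-f(-\,\cdot)$ has $\ell^1$ norm $O(|k|)$ and is supported where $g\lesssim1/N$.

### 2.1. A Gaussian model

Fix $N$ and $\theta\in[0,1]$. All bounds will be uniform in $\theta$. Let
$$U^\theta=(1-\theta)U_{N/2}+\theta U_N,\qquad D(u)_k=\partial U^\theta/\partial\bar u_k .$$
Let $(W_\lambda)_{0\le\lambda\le1}$ be a Brownian motion in $V_N$ such that $W=W_1$ has law $\gamma_N$. The martingale $D_\lambda=\mathbb E[D(W)\mid\mathcal F_\lambda]$ is a cubic polynomial in $W_\lambda$, Wick ordered with respect to the law of $W_\lambda$. Set
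$$Z=-(1-\Delta)^{-1}\int_0^1D_\lambda\,d\lambda,\qquad \Theta=W+Z .$$
Then
$$\mathbb E|Z_k|^2\le2c_k^2J_N(k)\lessapprox c_k^2. \tag{2.2}$$
For a polynomial $Q$ on the real vector space $V_N$, define
$$[Q]_N=\sum_{j\ge0}\big\|\nabla^jQ(\Theta)[W^{(1)},\dots,W^{(j)}]\big\|_{L^2},$$
where the $W^{(j)}$ are copies of $W$, independent of each other and of $\Theta$. For example, $[u_k]_N\lessapprox\langle k\rangle^{-1}$.

### 2.2. Diagrams

A *diagram* is a connected multigraph without self-loops, with some free half-edges. At most one free half-edge is the *root*, and the others are *legs*. Each vertex has four half-edges, two of each sign. Edges join opposite signs.

A *decoration* assigns frequencies with $\langle\cdot\rangle\le N$ to the edges and free half-edges, with signed sum zero at each vertex. The frequency $k$ of the root is prescribed. A *diagram polynomial* is
$$Q=\sum_{\text{decorations}}a\prod_{\text{edges }e}c_{k_e}\ {:}\prod_{\text{legs }l}u_{k_l}^{\pm}{:}\,,$$
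where the coefficient $a$ depends on the decoration.

Substitute $\Theta=W+Z$ and apply Wick's theorem. This bounds $[Q]_N^2$ by a finite sum of *amplitudes*
$$\sum_{\text{decorations of }G}|a|\,|a'|\prod_{e\in G}c_{k_e}. \tag{2.3}$$
Here $G$ is built from the diagram and a conjugate copy, with coefficients $a$ and $a'$. Each leg replaced by $Z$ becomes an edge to a new *static* vertex with three new legs. All remaining legs are then paired. Two legs of the same copy, or of the same static vertex, are never paired. If there is no root and we subtract the constant $\mathbb EQ(\Theta)$, only connected graphs occur.

The *size* $M_e$ of an edge is the least dyadic number $\ge\langle k_e\rangle$. At a logarithmic cost we fix all sizes. Let $G_L$ consist of all vertices of $G$ and the edges with $M_e>L$. Write $e(\cdot)$ for the number of edges and $\ell(\cdot)$ for the number of independent cycles. Then
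$$\prod_ec_{k_e}\asymp\prod_L2^{-2e(G_L)},\qquad \#\{\text{decorations}\}\lesssim\prod_L2^{3\ell(G_L)}. \tag{2.4}$$
For the second bound, choose a spanning forest greedily, largest edges first. The edges outside it determine the decoration, and exactly $\ell(G_L)$ of them have size $>L$. This argument applies to any graph whose free half-edges have prescribed frequencies.

**Lemma 2.1.** *Suppose $|a|\le1$.*

*(a) For a rooted diagram with one vertex, $[Q]_N\lessapprox\langle k\rangle^2$.*

*(b) Consider a rooted diagram with two vertices joined by one or two edges. If some non-root frequency at the root vertex always has size $M$, then $[Q]_N\lessapprox\langle k\rangle^2M^{-1/2}$.*

*(c) For a diagram without root, $[Q-\mathbb EQ(\Theta)]_N\lessapprox N^{1/2}$ if there is one vertex. The bound is $N^{-1/2}$ if there are two vertices joined by one or two edges, one of which has size $N$.*

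*(d) If $Q=\sum_{M/2<\langle l\rangle\le M}a_l\,{:}|u_l|^2{:}$, then $[Q]_N\lessapprox M^{-1/2}$.*

*Proof.* In the rooted cases, join the two roots by an edge of weight $c_k$ and size $K\asymp\langle k\rangle$. This costs $\langle k\rangle^2$. Now $G$ is connected in all cases.

By (2.4), a component of $G_L$ with $h$ vertices and $e$ edges contributes $2^{3+e-3h}$. An isolated vertex has exponent $0$. If the component is all of $G$ and is $4$-regular, the exponent is $3-h$. Otherwise $e\le2h-1$, and the exponent is at most $-1$, except for a triple edge ($h=2$, $e=3$), where it is $0$.

In (a), a positive exponent occurs only for $L<K$, and it equals $1$. In (b), $G$ has at least four vertices, so no exponent is positive. For $K\le L<M$, the component of the first root vertex is neither a point nor a triple edge. This gains $K/M$.

The first bound in (c) is immediate. For the second, the component containing the edge of size $N$ has negative exponent for every $L<N$.

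In (d), regard $Q$ as a vertex of degree two. Its component has negative exponent for $L<M$. Also $|\mathbb EQ(\Theta)|\lessapprox M^{-1}$ by (2.2). ∎

## 3. The Gibbs measure

On $V_N$ define
$$R^\theta=U^\theta+(1-\theta^2)b_{N/2}m_{N/2}+\theta^2b_Nm_N,\qquad \mu_N^\theta\propto e^{-R^\theta}\gamma_N .$$
Thus $\mu_N^1=\mu_N$, and the marginal of $\mu_N^0$ on $V_{N/2}$ is $\mu_{N/2}$.

**Lemma 3.1.** *For every polynomial $Q$ and every $p<\infty$, $\|Q\|_{L^p(\mu_N^\theta)}\lessapprox[Q]_N$.*

*Proof.* We use the Boué–Dupuis formula [5, 20]. If $F$ is the sum of a polynomial bounded below and a bounded measurable function, then
$$-\log\mathbb Ee^{-F(W)}=\inf_X\mathbb E\Big[F(W+X_1)+\int_0^1\|\dot X_\lambda\|_{H^1}^2d\lambda\Big].$$
The infimum is over adapted paths with $X_0=0$ and finite expected cost.

Write $\dot X_\lambda=-(1-\Delta)^{-1}D_\lambda+\dot Y_\lambda$, with $Y_0=0$, and put $Y=Y_1$. Take $F=R^\theta$, and let $\mathcal E$ be the value of the functional at $\dot Y=0$. Since $D_\lambda$ is a martingale, the functional is at least
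$$\mathcal E+\mathbb E\big[R^\theta(\Theta+Y)-R^\theta(\Theta)-2\operatorname{Re}\langle D(W),Y\rangle+\|Y\|_{H^1}^2\big].$$
We claim that the bracket is at least $\frac12\|Y\|_{H^1}^2-\Xi$, where $\Xi$ does not depend on $Y$ and $\mathbb E\Xi\lessapprox1$.

The terms linear in $Y$ are bounded by
$$2\big(\|D(\Theta)-D(W)\|_{H^{-1}}+b_N\|\Theta\|_{H^{-1}}\big)\|Y\|_{H^1}.$$
The first factor has second moment $\lessapprox1$. For $D(\Theta)-D(W)$ this follows from the proof of Lemma 2.1(a): we sum over the joined root edge, and each graph has at least four vertices. The mass terms quadratic in $Y$ are nonnegative.

What remains is a convex combination, over $n\in\{N/2,N\}$, of
$$\int\Big(2(|\psi|^2-a_n)|y|^2+\operatorname{Re}(\psi^2\bar y^2)+2\operatorname{Re}(\psi\bar y)|y|^2+\tfrac12|y|^4\Big),$$
where $\psi=\Pi_n\Theta$ and $y=\Pi_nY$. With smooth Littlewood–Paley projections $\Delta_L$, put
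$$\Xi_n=\sum_L\Big(L^{-1}\|\Delta_L(|\psi|^2-a_n)\|_\infty+L^{-1}\|\Delta_L(\psi^2)\|_\infty+L^{-3/4}\|\Delta_L\psi\|_\infty\Big).$$
All moments of $\Xi_n$ are $\lessapprox1$. To see this, use hypercontractivity, Bernstein's inequality and (2.2). The $L^\infty$ norms of the $L$-th blocks of $\Pi_nW$, of $\Pi_nZ$, and of the Wick squares of $\Pi_nW$ are $\lessapprox L^{1/2}$, $L^{-1/2}$ and $L$ respectively. The paraproduct decomposition then bounds the blocks of the products involving $Z$ by $L^{1/2}$, up to the same loss.

Since $\|\Delta_Lg\|_1\lesssim\min(\|g\|_1,L^{-1}\|g\|_{W^{1,1}})$, the first three terms of the integral are bounded in absolute value by
$$C\Xi_n\big(\|y\|_4\|y\|_{H^1}+\|y\|_4^{9/4}\|y\|_{H^1}^{3/4}\big)\le\tfrac12\|y\|_4^4+\tfrac14\|y\|_{H^1}^2+C(1+\Xi_n)^{16}.$$
This proves the claim.

Apply the formula to $F=R^\theta-f$, and use $-\log\mathbb Ee^{-R^\theta(W)}\le\mathcal E$. We obtain
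$$\log\int e^f\,d\mu_N^\theta\le\mathbb E\Xi+\mathbb E\sup_y\big(f(\Theta+y)-\tfrac12\|y\|_{H^1}^2\big).$$
This holds for bounded continuous $f$, and hence for continuous $f\ge0$.

Let $Q$ have degree $d\ge1$ and $[Q]_N=1$. Operator norms are bounded by Hilbert–Schmidt norms, so Taylor's formula gives $|Q(\Theta+y)|\lesssim\Xi'(1+\|y\|_{H^1})^d$ with $\|\Xi'\|_{L^2}\le1$. Taking $f=|Q|^{1/d}$ gives $\log\int e^fd\mu_N^\theta\lessapprox1$. Chebyshev's inequality finishes the proof. ∎

The next lemma removes the loss in $N$.

**Lemma 3.2.** *If $f$ has polynomial growth and depends only on $\Pi_{N/2}u$, then*
$$\Big|\frac d{d\theta}\int f\,d\mu_N^\theta\Big|\lesssim N^{-1/3}\|f\|_{L^2(\mu_N^\theta)} .$$

*Proof.* The derivative equals $-\operatorname{Cov}(f,\partial_\theta R^\theta)$. Let $S=\{l:N/2<\langle l\rangle\le N\}$. Obtain $\Psi$ from $U_N-U_{N/2}$ by dividing each Wick monomial by its number of factors with frequency in $S$. Then
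$$U_N-U_{N/2}=\sum_{l\in S}\sum_\pm\big(u_l^\pm-c_l\,\partial_{u_l^\mp}\big)\partial_{u_l^\pm}\Psi .$$
Set $\Gamma(g)=\sum_{l\in S}\sum_\pm c_l\,\partial_{u_l^\pm}\Psi\,\partial_{u_l^\mp}g$. Integrating by parts in the variables $u_l$, $l\in S$, gives
$$\int f\,(U_N-U_{N/2})\,d\mu_N^\theta=-\int f\,\Gamma(R^\theta)\,d\mu_N^\theta .$$
This also holds for $f=1$. We may therefore replace $\partial_\theta R^\theta$ in the covariance by
$$Q=2\theta(b_Nm_N-b_{N/2}m_{N/2})-\theta\,\Gamma(U_N)-\theta^2b_N\Gamma(m_N).$$

Expand $\Gamma(U_N)$ in Wick monomials. The parts of degrees six and four have two vertices joined by one or two edges, one of size $N$. The quadratic part is $\sum q_k\,{:}|u_k|^2{:}$, with $|q_k|\lesssim\log 2N$.

For $k\notin S$, the sum over the distinguished edge $l\in S$ cancels the division in the definition of $\Psi$. Hence
$$q_k=\tfrac14\cdot4\cdot2\cdot2\;\delta J_N(k)=4\,\delta J_N(k).$$
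The factors $4,2,2$ count the free leg of each vertex and the pairings of the other legs. By (2.1), $q_k$ cancels $2(b_N-b_{N/2})=4\,\delta J_N(0)$ up to $O(|k|/N)$.

Finally, $\Gamma(m_N)$ is a quartic Wick polynomial with coefficients $O(N^{-2})$, plus $\sum_k O(N^{-1})\,{:}|u_k|^2{:}$. So the quadratic part of $Q$ has coefficients $\lessapprox\langle k\rangle/N$ for all $k$. Lemmas 2.1(c,d) and 3.1 give $\|Q-\mathrm{const}\|_{L^2(\mu_N^\theta)}\lessapprox N^{-1/2}$. ∎

**Proposition 3.3.** *The measures $\mu_N$ converge weakly on $H^{-s}$ to a measure $\mu=\mu_\infty$ satisfying (1.2). If $Q$ is a polynomial on $V_M$ and $[Q]_N\lessapprox X$ for all $N\ge M$, then*
$$\|Q\|_{L^p(\mu_N)}\lesssim M^\varepsilon X\qquad(M\le N\le\infty). \tag{3.1}$$
*In particular, in $L^p(\mu_N)$ and uniformly for $M\le N\le\infty$,*
$$\|u_k\|_p\lesssim\langle k\rangle^{-1+\varepsilon},\qquad\|m_M-m_{M/2}\|_p\lesssim M^{-1/3},\qquad\|\mathcal N_M(u)_k\|_p\lesssim\langle k\rangle^2M^\varepsilon. \tag{3.2}$$

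*Proof.* Summing Lemma 3.2 over dyadic scales, for bounded $f$, gives $\|(\Pi_M)_*\mu_N-\mu_M\|_{\rm TV}\lesssim M^{-1/3}$. So the finite-dimensional marginals converge in total variation, and they define $\mu$.

For (3.1), apply Lemma 3.1 at $N=M$. Then sum Lemma 3.2 with $f=|Q|^p$, bounding $\|f\|_2$ by Lemma 3.1. Fatou's lemma covers $N=\infty$. The bounds (3.2) follow from Lemma 2.1, and the first gives tightness on $H^{-s}$. ∎

## 4. Existence and invariance

Put $\xi^M=\mathcal N_M-\mathcal N_{M/2}$. Let $\mathcal L_M$ denote differentiation along the vector field $-i((1-\Delta)u+\mathcal N_M(u))$. Let $\mathcal L_0$ denote differentiation along $-i(1-\Delta)u$.

**Lemma 4.1 (normal form).** *For each $M$ and $k$ there is a cubic polynomial $P=P^M_k$ on $V_M$, with $O(M^6)$ bounded coefficients, such that for $M\le M'\le N$,*
$$\|P\|_{L^p(\mu_N)}\lesssim\langle k\rangle^3M^{-1},\qquad\|\xi_k^M-\mathcal L_{M'}P\|_{L^p(\mu_N)}\lesssim\langle k\rangle^3M^{-1/6}(M')^\varepsilon .$$

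*Proof.* If $\langle k\rangle>M^{1/2}$, or if $M$ is bounded, take $P=0$ and use (3.2). Otherwise write
$$\xi_k^M=\sum{:}u_{k_1}\bar u_{k_2}u_{k_3}{:}+2\,\delta J_M(0)\,u_k,$$
where $k_1-k_2+k_3=k$ and $M/2<\max\langle k_j\rangle\le M$. With $x=k_1-k$ and $y=k_3-k$, let
$$\Omega=\omega_{k_1}-\omega_{k_2}+\omega_{k_3}=\omega_k-2x\cdot y .$$
Call a triple *resonant* if $|\Omega|\le M^{5/3}$. Then
$$\sum_{\rm res}c_{k_1}c_{k_2}c_{k_3}\lesssim M^{-1/3}\log M. \tag{4.1}$$
Indeed, suppose $|x|\ge|y|$. Resonance forces $|x|,|x+y|\gtrsim M$, so $c_{k_1}c_{k_2}\lesssim M^{-4}$. For each of the $O(M^3)$ values of $x$, the frequency $k_3$ lies in a slab of width $O(M^{2/3})$. On this slab $\sum c_{k_3}\lesssim M^{2/3}\log M$.

Define
$$P=\sum_{\rm nonres}\frac i\Omega\,{:}u_{k_1}\bar u_{k_2}u_{k_3}{:}\,.$$
Its norm is bounded by Lemma 2.1(a) and (3.1).

Differentiate one monomial along the Wick cubic part of the vector field, and expand in Wick monomials. The term of degree one is
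$$-2i\,(c_{k_2}c_{k_3}-c_{k_1}c_{k_3}+c_{k_1}c_{k_2})\,u_k=-2i\,\Omega\,c_{k_1}c_{k_2}c_{k_3}u_k .$$
This identity is what matches the dynamical and static counterterms. It gives
$$\mathcal L_{M'}P=\sum_{\rm nonres}\big({:}u_{k_1}\bar u_{k_2}u_{k_3}{:}+2c_{k_1}c_{k_2}c_{k_3}u_k\big)-ib_{M'}P+Q,$$
where $Q$ collects the terms of degrees three and five.

If $l$ is the frequency of the differentiated factor, then $|\Omega|^{-1}\le M^{1/3}c_l$. So $M^{-1/3}Q$ is a sum of polynomials as in Lemma 2.1(b), and $[Q]_N\lessapprox\langle k\rangle^2M^{-1/6}$. By (2.1) and (4.1), the coefficient of $u_k$ in $\xi^M_k-\mathcal L_{M'}P$ is $O(M^{-1/3}\log M)$.

It remains to show
$$\Big[\sum_{\rm res}{:}u_{k_1}\bar u_{k_2}u_{k_3}{:}\Big]_N\lessapprox\langle k\rangle^3M^{-1/6}. \tag{4.2}$$
Consider a graph in (2.3). If the three legs of the first copy do not all end at one vertex, the argument of Lemma 2.1(b) bounds the amplitude by $\langle k\rangle^4/M$, up to $N^\varepsilon$.

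If they do, the sum over their frequencies factors out and is bounded by (4.1). To bound the remaining factor, drop the frequency restrictions and insert the single triple $(k,0,0)$, of weight $c_k$. The proof of Lemma 2.1(a) shows that this factor is $\lessapprox\langle k\rangle^6$. This proves (4.2), and (3.1) concludes. ∎

We will use Young's inequality [21]: on a bounded interval, $|\int f\,dg|\lesssim\|f\|_{C^{3/5}}\|g\|_{C^{3/5}}$. The ordinary chain rule holds for such integrals.

**Proposition 4.2.** *Let $u$ solve (1.1) with $u(0)$ of law $\mu_N$, and put $I_k^M(t)=\int_0^t\xi^M_k(u)\,dt'$. Uniformly in $M\le N$,*
$$\big\|\,\|I^M_k\|_{C^{3/5}[0,1]}\big\|_{L^p}\lesssim\langle k\rangle^4M^{-1/30}.$$

*Proof.* Take $M'=\min(N,M^{600})$ and $\zeta^M_k=\xi^M_k-\mathcal L_{M'}P^M_k$. Stationarity, (3.2), Lemma 4.1 and a union bound give a random $\mathcal A\ge1$, with all moments bounded uniformly in $N$, such that for all $k$ and $M\le N$,
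$$|u_k(0)|+\|u_k\|_{L^{10}[0,1]}\le\mathcal A,\qquad\|\xi^M_k(u)\|_{L^{10}[0,1]}\le\mathcal A\langle k\rangle^4M^{1/100}, \tag{4.3}$$
$$\|\zeta^M_k(u)\|_{L^1[0,1]}+\max_{t\in[0,1]\cap M^{-1}\mathbb Z}|P^M_k(u(t))|\le\mathcal A\langle k\rangle^4M^{-1/7}. \tag{4.4}$$
For $0\le T\le1$ define
$$X(T)=\mathcal A+\max_{k,\,M\le N}\ \langle k\rangle^{-4}M^{1/8}\sup_{0\le t\le T}|I_k^M(t)| .$$
Only finitely many terms are nonzero, so $X$ is continuous. Also $X(0)=\mathcal A$.

On $[0,T]$, writing $X=X(T)$, we have
$$|I^M_k(t)-I^M_k(t')|\lesssim X\langle k\rangle^4\min\big(M^{-1/8},\,M^{1/100}|t-t'|^{9/10}\big).$$
Interpolate with weights $1/3$ and $2/3$, and then use (1.1). This gives
$$\|I^M_k\|_{C^{3/5}[0,T]}\lesssim X\langle k\rangle^4M^{-1/30},\qquad\|u_k\|_{C^{3/5}[0,T]}\lesssim X\langle k\rangle^4. \tag{4.5}$$

By the chain rule, with $P=P^M_k$,
$$I^M_k(t)=P(u(t))-P(u(0))+\int_0^t\zeta^M_k(u)\,dt'-\sum_{M'<K\le N}\int_0^t\nabla P(u)[-i\,dI^K].$$
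The last sum is empty unless $M'=M^{600}$. By (4.5) and Young's inequality it is
$$\lesssim M^6(XM^4)^3M^{-20}=X^3M^{-2}.$$

Fix a number $M_0\ge1$. For $M>M_0$, use the identity and (4.4) at times in $M^{-1}\mathbb Z$, and use (4.3) between these times. For $M\le M_0$, use (4.3) alone. We obtain, with an absolute constant $C\ge1$,
$$X(T)\le C\mathcal AM_0^{1/7}+CM_0^{-1}X(T)^3 .$$
Choose $M_0=C'\mathcal A^3$ with $C'$ large. Then $X(T)$ never equals $2C\mathcal AM_0^{1/7}$. By continuity $X(1)\lesssim\mathcal A^2$, and (4.5) proves the proposition. ∎

**Proof of Theorem 1.** By (1.2), the law of $u^N$ is within $O(N^{-1/3})$ in total variation of the law of the stationary solution $u$ of (1.1). It suffices to treat the latter.

For $M\le N$ we have $\rho_k^M=-i\sum_{M<K\le N}I^K_k$. So Proposition 4.2 and stationarity give (1.5), uniformly in $N$. Taking $M=1$ in (1.5) and using (3.2), we get, on bounded time intervals,
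$$\|u_k(t)-u_k(t')\|_{L^p}\lesssim\min\big(\langle k\rangle^{-1+\varepsilon},\ \langle k\rangle^4|t-t'|^{3/5}\big).$$
Interpolation and Kolmogorov's criterion give $\eta=\eta(s)\in(0,1)$ such that
$$\big\|\,\|u\|_{C^\eta([-T,T];H^{-s+\eta})}\big\|_{L^p}\le C_{p,T}. \tag{4.6}$$
This proves tightness. The same argument gives (4.6) for every Gibbs solution.

Any limit is stationary with marginal $\mu$. For fixed $M$ and $k$, the function $\rho^M_k$ depends continuously on the path, so (1.5) passes to the limit by lower semicontinuity. Conservation of $m_N$ and (3.2) give
$$\|m_M(u(t))-m_M(u(0))\|_{L^p}\lesssim M^{-1/3}.$$
This also passes to the limit, so $m$ is conserved. Finally, disintegrate the limiting law with respect to $u(0)$. ∎

**Remark 4.3.** No Gibbs solution has the form $e^{i\vartheta(t)}e^{it\Delta}u(0)$ with a random real phase $\vartheta$.

To see this, take $k=0$ in Lemma 4.1. Invariance of $\mu_M$ gives
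$$\int\bar u_0\,\mathcal L_MP\,d\mu_M=-\int P\,\mathcal L_M\bar u_0\,d\mu_M\longrightarrow0.$$
By Lemma 4.1, (1.2) and (3.2), it follows that $\int\bar u_0\,\xi_0^M\,d\mu\to0$. For a solution of the stated form, invariance of $\mu$ would force $\int\bar u_0u_{k_1}\bar u_{k_2}u_{k_3}\,d\mu=0$ for every nonresonant triple. Then (4.2) would give $\delta J_M(0)\int|u_0|^2d\mu\to0$. This is false, since $u_0$ has a density by (1.2).

## 5. Uniqueness to all orders

Let $u$ be either the stationary solution of (1.1) or a Gibbs solution. In the second case put $N=\infty$ and $m_\infty=m$.

Let $\chi=1-\mathbf 1_{k_1=k_2}-\mathbf 1_{k_2=k_3}$, and let $U^\circ_M$ be $U_M$ with $\chi$ inserted in its Fourier sum. For $\langle k\rangle\le M$,
$$\mathcal N_M(u)_k=\mathcal N^\circ_M(u)_k+2m_M(u)u_k,\qquad \mathcal N^\circ_M(u)_k:=\partial_{\bar u_k}U^\circ_M+(b_M-2c_k)u_k .$$
Set $\mathfrak m=m_N(u(0))$ and $w(t)=e^{2it\mathfrak m}u(t)$. Each $w(t)$ has law $\mu_N$, because the mass is conserved and both $m_N$ and $\mu_N$ are invariant under constant phase rotations. For $\langle k\rangle\le M\le N$,
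$$dw_k=-i\big(\omega_kw_k+\mathcal N_M^\circ(w)_k\big)dt+d\tilde\rho^M_k,\qquad d\tilde\rho^M_k=e^{2it\mathfrak m}d\rho^M_k+2i(\mathfrak m-m_M(w))w_k\,dt .$$
By (3.2), $\tilde\rho^M_k$ also satisfies (1.5). The moments of $\|w_k\|_{C^{3/5}[-1,1]}$ are $O(\langle k\rangle^4)$.

Fix $r\ge2$, cutoffs $1/\tau\le M_0\le\dots\le M_r\le N$, and a frequency with $\langle k\rangle\le M_0$. Let $\mathcal K_j$ be differentiation along $-i\mathcal N^\circ_{M_j}$. Define polynomials $F_j(\sigma)$ on $V_{M_j}$ by
$$F_0(\sigma)=e^{\sigma\mathcal L_0}u_k,\qquad F_j(\sigma)=\int_0^\sigma e^{(\sigma-\sigma')\mathcal L_0}\mathcal K_jF_{j-1}(\sigma')\,d\sigma' .$$
Apply the chain rule to $t'\mapsto\sum_{j<r}F_j(t-t')(w(t'))$. The terms telescope, leaving
$$\begin{aligned}w_k(t)={}&\sum_{j<r}F_j(t)(u(0))+\int_0^t\big(\mathcal K_rF_{r-1}(t-t')\big)(w(t'))\,dt'\\&+\sum_{j<r}\int_0^t\nabla F_j(t-t')(w(t'))\big[d\tilde\rho^{M_{j+1}}(t')\big].\end{aligned} \tag{5.1}$$
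The integrand of the middle term involves the solution at only one time, where its law is known.

**Proposition 5.1.** *For $|\sigma|\le\tau$ and every finite $N\ge M_r$,*
$$[\mathcal K_rF_{r-1}(\sigma)]_N\le C_{r,\varepsilon}N^\varepsilon\,\tau^{(r-17)/80}.$$

We prove this in Section 6.

**Proof of Theorem 2.** Let $A'=2A/\eta$, with $\eta$ from (4.6). Choose $M_0\in[\tau^{-A'},2\tau^{-A'})$ and $r\ge17+880A'$. Put $M_{j+1}=M_j^{d}$, where $d$ is a large integer depending on $r$.

The coefficients of $F_j$ and $\partial_\sigma F_j$ have absolute sum $O(M_j^{C_r})$. By Young's inequality, the $j$-th integral in the last line of (5.1) has $L^p$ norm $\lesssim M_j^{C'_r}M_{j+1}^{-1/30}$. This is at most $M_0^{-10}$ if $d$ is large.

For the middle term, use Proposition 5.1 and (3.1) with $\varepsilon=d^{-r}$. Its $L^p$ norm is $\lesssim M_0\tau^{11A'}\lesssim M_0^{-10}$. Also $\|\mathfrak m-m_{M_r}(u(0))\|_{L^p}\lesssim M_r^{-1/3}$. So the deterministic maps
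$$\mathcal S_k(t,\phi)=e^{-2itm_{M_r}(\phi)}\sum_{j<r}F_j(t)(\phi)$$
satisfy
$$\|u_k(t)-\mathcal S_k(t,u(0))\|_{L^p}\lesssim M_0^{-10}\qquad(|t|\le\tau,\ \langle k\rangle\le M_0).$$

Let $t^*$ be a point of $M_0^{-1}\mathbb Z\cap[-\tau,\tau]$ nearest to $t$, and set
$$\mathcal S(t,\phi)=\sum_{\langle k\rangle\le M_0}\mathcal S_k(t^*,\phi)e^{ik\cdot x}.$$
There are $O(M_0^4)$ pairs $(k,t^*)$. Using (4.6) for $u(t)-\Pi_{M_0}u(t^*)$, we conclude that
$$\mathbb E\sup_{|t|\le\tau}\|u(t)-\mathcal S(t,u(0))\|_{H^{-s}}\lesssim M_0^{-\eta}\le\tau^{2A}.$$

The map $\mathcal S$ depends only on $\Pi_{M_r}\phi$. It is the same for every $N\ge M_r$ and for every Gibbs solution. Take $B=(A'+1)d^r$. By Markov's inequality and (1.2), each process in Theorem 2 stays within $\tau^A/2$ of $\mathcal S(\cdot,\phi)$ outside an event of probability $O(\tau^A)$. This proves the first two assertions. The last follows from Borel–Cantelli along $\tau=2^{-j}$. ∎

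## 6. Proof of Proposition 5.1

We need a lattice count of a kind used in [7, 12].

**Lemma 6.1.** *Let $1\le L_1\le L_2$. Consider $x,y\in\mathbb Z^3$ of length $O(N)$, both zero or both nonzero. Suppose that $x$, $y$ and $x+y$ lie in given balls of radius $O(L_2)$, and that one of them lies in a given ball of radius $O(L_1)$. Then the number of pairs with a given value of $x\cdot y$ is $\lessapprox(L_1L_2)^2$.*

*Proof.* If $x_jy_j\ne0$ for some $j$, fix the other coordinates of $x$ and $y$, in $O(L_1^2L_2^2)$ ways. Then apply the divisor bound to $x_jy_j$. Otherwise $x$ and $y$ have disjoint supports. There are $O(L_1^3)$ such pairs if $x+y$ lies in the small ball, and $O(L_1L_2^2)$ in the other cases. ∎

**Step 1: expansion into diagrams.** The operator $e^{\sigma\mathcal L_0}$ multiplies a Wick monomial ${:}\prod_lu_{k_l}^{\iota_l}{:}$ by $e^{-i\sigma E}$, where $E=\sum_l\iota_l\omega_{k_l}$ is its *energy*. The linear part of $\mathcal K_j$ multiplies the monomial by $O(\log 2N)$. By Wick's product rule, the cubic part of $\mathcal K_j$ maps it to
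$$-i\sum_{I\ne\emptyset}\Big(\sum_{l\in I}\iota_l\omega_{k_l}\Big)\Big(\prod_{l\in I}c_{k_l}\Big)\ {:}\prod_{l\notin I}u_{k_l}^{\iota_l}\cdot\Big(\prod_{l\in I}\partial_{u_{k_l}^{-\iota_l}}\Big)U^\circ_{M_j}{:}\,. \tag{6.1}$$
The set $I$ consists of the differentiated factor and the factors contracted afterwards. We summed over the choice of the differentiated factor within $I$, using $1=\omega_{k_l}c_{k_l}$.

Thus $\mathcal K_rF_{r-1}(\sigma)$ is a finite sum of rooted diagram polynomials. Each use of (6.1) creates one vertex. We fix one diagram; the term with no vertex is trivially $\lessapprox\tau^{r-1}$.

Call the vertices of the diagram *dynamic*. Those created by $\mathcal K_1,\dots,\mathcal K_{r-1}$ are *timed*, and we let $n$ be their number. A vertex created by $\mathcal K_r$ is *final*.

Fix a graph $G$ in (2.3) and the sizes of its edges. We do not join the roots this time. For each dynamic vertex $v$ other than the first of its copy, choose a largest edge $e(v)$ among those coming from its set $I$. Call it the *parent edge*. The parent edges form one tree in each copy. Put
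$$\kappa_v=M_{e(v)}^{-2}\Big|\sum_{l\in I}\iota_l\omega_{k_l}\Big|\lesssim1 .$$
At the first vertex, $I$ is the root and the two factors in (6.1) cancel. There we put $\kappa_v=1$.

**Step 2: the time integrals.** Suppose $\sigma>0$; the other case is symmetric. Let $E_0=\omega_k,E_1,\dots,E_{r-1}$ be the successive energies. Fourier inversion gives the standard formula (see [15, 17])
$$\int_{\substack{\sigma_j\ge0\\ \sum\sigma_j=\sigma}}\prod_{j=0}^{r-1}e^{-i\sigma_jE_j}=\frac{e^{\sigma/\tau}}{2\pi}\int_{\mathbb R}e^{-i\alpha\sigma}\prod_{j=0}^{r-1}\frac{i}{\alpha-E_j+i/\tau}\,d\alpha .$$
With $q_j=\lfloor\tau E_j\rfloor$, its modulus is $\lesssim\tau^{r-1}\int\prod_j\langle\alpha-q_j\rangle^{-1}d\alpha$. The sum of the last integral over the possible $q_1,\dots,q_{r-1}$ is $O((\log 2N)^r)$.

We may therefore fix all $q_j$ in both copies. The energy change $\Omega_v$ at each timed vertex then lies in a fixed interval of length $2/\tau$. Let $\pi_L$ be the number of parent edges in $G_L$. It remains to bound
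$$\tau^{2(r-1-n)}\prod_L2^{-2e(G_L)+2\pi_L}\sum_{\text{decorations}}\ \prod_{v\text{ timed}}\tau\kappa_v, \tag{6.2}$$
where the decorations satisfy these constraints and have $\chi\neq0$ at each timed vertex.

**Step 3: counting at one vertex.** Order the vertices as follows: the timed vertices of the first copy in order of creation, then those of the second copy, then all others. The last group induces a subgraph $G^\circ$.

Let $v$ be timed, and suppose all frequencies at earlier vertices are fixed. At least one frequency $p$ at $v$ is then known, namely that of its root or parent edge. The two half-edges of the opposite sign carry $p+x$ and $p+y$, and the remaining one carries $p+x+y$. We have $\Omega_v=\pm2x\cdot y$. The condition $\chi\ne0$ says that $x$ and $y$ are both zero or both nonzero.

Let $G^v$ be the graph induced by $v$ and the later vertices. Group the edges of $G^v_L$ at $v$ according to the component of $G^v_L-v$ that they enter. Then
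$$j_L(v):=\ell(G^v_L)-\ell(G^v_L-v)=\sum_{\text{groups}}(\#\text{group}-1)\in\{0,1,2\}.$$
This number is nonincreasing in $L$.

If an edge is alone in its group, sum the frequency constraints over the component it enters. This places its frequency in a ball of radius $O(L)$ whose center depends only on the frequencies already fixed. Known frequencies, and those of size $\le L$, also lie in such balls.

Let $L_1$ be the least $L$ with $j_L(v)\le1$, and $L_2$ the least $L$ with $j_L(v)=0$. The hypotheses of Lemma 6.1 hold, and $L_1L_2=\prod_L2^{j_L(v)}$. Since $\Omega_v$ takes $O(1/\tau)$ values,
$$\sum_{\text{frequencies at }v}\tau\kappa_v\lessapprox(L_1L_2)^2=\prod_L2^{2j_L(v)}. \tag{6.3}$$

**Step 4: vertices that gain.** Choose a dyadic $\Lambda$ with $\frac12\tau^{-1/8}<\Lambda\le\tau^{-1/8}$. Let $\mathrm{in}_L(v)$ and $\mathrm{out}_L(v)$ count the edges of $G_L$ from $v$ to earlier and later vertices. Call a timed vertex *good* if, for some $L\in[\Lambda,\Lambda^2)$, one of the following holds:

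1. $\mathrm{out}_L(v)\le1$;
2. $v$ is in the first copy and $\mathrm{in}_L(v)=\mathrm{out}_L(v)=2$.

We claim that (6.3) improves by a factor $\Lambda^{-1}$ at a good vertex.

In case 1, $j_L(v)=0$, so $L_2\le\Lambda^2$. The trivial count gives
$$\tau(L_1L_2)^3\le\Lambda^{-4}(L_1L_2)^2.$$

In case 2, two frequencies at $v$ are known, so $L_1=1$. Because $v$ is in the first copy, they are exactly the frequencies of $I$ in (6.1).

If these two have the same sign, then $z=x+y$ is known and $|y-z/2|^2$ lies in an interval of length $O(1/\tau)$. Fixing two coordinates of $y$ leaves $O(\tau^{-1/2})$ choices. So the sum is $O(\tau^{1/2}L_2^2)$.

If they have opposite signs, we may take them to be $p$ and $p+x$. Both have size $>\Lambda$, so
$$\kappa_v=M_{e(v)}^{-2}\,\big||p+x|^2-|p|^2\big|\lesssim\min(1,|x|/\Lambda).$$
This is an equilibrium version of the cancellation along irregular chains in [14]. It vanishes for $x=0$. For $x\ne0$ there are $O(L_2^2(1+(\tau|x|)^{-1}))$ choices of $y$. The sum is therefore
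$$\lesssim\min(1,|x|/\Lambda)\,(\tau+|x|^{-1})\,L_2^2\lesssim\Lambda^{-1}L_2^2 .$$
This proves the claim.

**Step 5: the powers of the frequencies cancel.** Let $g$ be the number of good vertices. Sum over the timed vertices successively, and count the decorations of $G^\circ$ by (2.4). Since $\sum_vj_L(v)=\ell(G_L)-\ell(G^\circ_L)$, the quantity (6.2) is
$$\lessapprox\tau^{2(r-1-n)}\Lambda^{-g}\prod_L2^{-d_L},\qquad d_L=2\big(e(G_L)-\ell(G_L)-\pi_L\big)-\ell(G^\circ_L). \tag{6.4}$$

Consider a component $C$ of $G_L$. Suppose it has $h$ static vertices and $f$ final vertices, and that its dynamic vertices form $\nu$ trees under the parent edges in $C$. Then $f\le\min(\nu,2)$. The contribution of $C$ to $d_L$ is
$$d(C)=2(h+\nu-1)-\ell(G^\circ_L\cap C).$$

Every vertex of $G$ is connected to a root. Hence a component of $G_L^\circ$ with $q$ vertices has at most $2q-1$ edges, and so at most $q$ independent cycles. It follows that $\ell(G_L^\circ\cap C)\le h+f$. Since there are no self-loops, this cycle number is zero when $h+f\le1$.

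If $\nu=0$, these facts give $d(C)\ge0$. If $\nu\ge1$, they give $d(C)\ge h+2\nu-2-f\ge h-f$. The middle expression is negative only when $h=0$ and $\nu=f=1$, and then $d(C)=0$.

Let $h_L$ be the number of static vertices in those components of $G_L$ that contain a dynamic vertex. We have shown
$$d_L\ge\max(0,\,h_L-2). \tag{6.5}$$

**Step 6: the gain is proportional to the order.** Fix $L\in[\Lambda,\Lambda^2)$. The sum of $\mathrm{out}_L-\mathrm{in}_L$ over any component of $G_L$ is zero. The components containing dynamic vertices have at most $h_L+2$ vertices that are not timed. Hence
$$\sum_{v\text{ timed}}\big(\mathrm{out}_L(v)-\mathrm{in}_L(v)\big)\le4h_L+8 .$$

A good vertex contributes at least $-4$. Any other timed vertex has $\mathrm{out}_L\ge2$, so it contributes at least $0$. If it is in the first copy, it contributes at least $1$, since otherwise it would fall under case 2. Therefore $n-5g\le4h_L+8$, and (6.5) gives
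$$d_L\ge\tfrac14(n-5g-16)_+ .$$

There are $\log_2\Lambda$ such scales $L$, and $d_L\ge0$ at all other scales. So (6.4) is at most
$$\tau^{2(r-1-n)}\Lambda^{-g-\frac14(n-5g-16)_+}\le\tau^{2(r-1-n)}\Lambda^{-(n-16)/5}\le\Lambda^{-(r-17)/5}\lesssim\tau^{(r-17)/40}.$$
This bounds $[\mathcal K_rF_{r-1}(\sigma)]_N^2$ up to a factor $C_{r,\varepsilon}N^\varepsilon$, and proves Proposition 5.1. ∎

## References

For Wick calculus and Gaussian hypercontractivity, see [4].

1. S. Albeverio, A. B. Cruzeiro, *Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids*, Comm. Math. Phys. 129 (1990).
2. Z. Ammari, S. Farhat, V. Sohinger, *Almost sure existence of global solutions for general initial value problems*, arXiv:2305.17789.
3. N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).
4. S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
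5. M. Boué, P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. 26 (1998).
6. J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).
7. J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).
8. J. Bourgain, *Invariant measures for the Gross–Piatevskii equation*, J. Math. Pures Appl. 76 (1997).
9. B. Bringmann, Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, Invent. Math. 236 (2024).
10. N. Burq, L. Thomann, N. Tzvetkov, *Remarks on the Gibbs measures for nonlinear dispersive equations*, Ann. Fac. Sci. Toulouse Math. 27 (2018).
11. Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measure and global strong solutions for the Hartree NLS equation in dimension three*, J. Math. Phys. 62 (2021), 031514.
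12. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
13. Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures and global strong solutions for nonlinear Schrödinger equations in dimension two*, Ann. of Math. 200 (2024).
14. Y. Deng, Z. Hani, *Full derivation of the wave kinetic equation*, Invent. Math. 233 (2023).
15. L. Erdős, H.-T. Yau, *Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation*, Comm. Pure Appl. Math. 53 (2000).
16. P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).
17. J. Lukkarinen, H. Spohn, *Weakly nonlinear Schrödinger equation with random initial data*, Invent. Math. 183 (2011).
18. P. T. Nam, R. Zhu, X. Zhu, *$\Phi^4_3$ theory from many-body quantum Gibbs states*, arXiv:2502.04884.
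19. T. Oh, L. Thomann, *A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schrödinger equations*, Stoch. Partial Differ. Equ. Anal. Comput. 6 (2018).
20. A. S. Üstünel, *Variational calculation of Laplace transforms via entropy on Wiener space and applications*, J. Funct. Anal. 267 (2014).
21. L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
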